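\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{qthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\del}{\partial}
\newcommand{\Sym}{\mathfrak S_N}
\newcommand{\A}{\mathcal A}
\newcommand{\St}{\mathcal S}

\title{Optimal bounds for tunnel number under connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the connected sum of nontrivial knots $K_1,\dots,K_n$ in $S^3$. When the summands are m-small, the tunnel number $t(K)$ is known to be at least $\sum t(K_i)$. We find the optimal bound that holds with no hypothesis on the summands:
$$\frac12\Big(1+\sum_{i=1}^n t(K_i)\Big)\ \le\ t(K)\ \le\ \sum_{i=1}^n t(K_i)+(n-1).$$
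The lower bound is new, and it is attained by prime knots for every $n$. For $n=2$ we determine all triples $(t(K_1),t(K_2),t(K))$. We also give the optimal constant for knots in closed orientable manifolds without $S^1\times S^2$ summands.
\end{abstract}
\maketitle

\section{Introduction}

Let $K_i\subset M_i$ $(i=1,\dots,n)$ be knots in closed orientable 3-manifolds, let $K$ be their connected sum, and let $X_i$ and $X$ be the exteriors. Heegaard genus and tunnel number carry the same information, since $g(X)=t(K)+1$. We mostly use tunnel number, and write $t_i=t(K_i)$. The inequality $t(K)\le\sum t_i+(n-1)$ is elementary and sharp \cite{KRadd}. This paper is about how small $t(K)$ can be.

A knot is \emph{m-small} if its exterior contains no essential surface with meridional boundary. For m-small summands Kobayashi and Rieck \cite{KR,KRfull}, extending work of Morimoto \cite{Mo2}, proved two theorems. Their Numerical Theorem says that $t(K)\ge\sum t_i$. The other, Morimoto's Conjecture, says that $t(K)<\sum t_i+(n-1)$ only if a proper subsum has a primitive meridian. For general knots the conjecture is false \cite{KRadd}, even for prime summands \cite{LQ}. The inequality fails too. Morimoto \cite{Mo1} found knots with $(t_1,t_2,t(K))=(2,1,2)$, and Kobayashi \cite{Ko} showed that $\sum t_i-t(K)$ is unbounded. The smallest value of $t(K)/\sum t_i$ that we know of in the literature on knots in $S^3$ is $3/5$, from Nogueira's triple $(3,2,3)$ \cite{No}.

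In the opposite direction, Scharlemann and Schultens \cite{SS1,SS2} proved for prime knots in $S^3$ that $t(K)\ge n$ and $t(K)\ge\frac13\sum t_i$, with $\frac25$ in place of $\frac13$ if no summand is 2-bridge. Schirmer \cite{Sch} proved that $t(K)\ge\max t_i$, which gives the constant $\frac12$ when $n=2$. Taylor and Tomova \cite{TT} combined the bound $t(K)\ge n$ with the m-small bound.

We show that the correct constant is $\frac12$ for every $n\ge2$. The first result is the inequality.

\begin{thm}[The Numerical Theorem]\label{thm:num}
If no $M_i$ has an $S^1\times S^2$ summand, then
$$t(K)\ \ge\ \frac12\sum_{i=1}^n t_i .$$
If the $K_i$ are nontrivial knots in $S^3$, then
$$t(K)\ \ge\ \frac12\Big(1+\sum_{i=1}^n t_i\Big).$$
\end{thm}

\begin{qthm}[The Numerical Theorem (\ref{thm:num}) in terms of genus]
For nontrivial knots in $S^3$,
$$\frac12\Big(\sum_{i=1}^n g(X_i)-n+3\Big)\ \le\ g(X)\ \le\ \sum_{i=1}^n g(X_i).$$
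\end{qthm}

The second result says that neither inequality of Theorem \ref{thm:num} can be improved.

\begin{thm}[The Sharpness Theorem]\label{thm:sharp}
Let $n\ge2$.
\begin{enumerate}
\item For every $t\ge n$ there are prime knots $K_1,\dots,K_n\subset S^3$ with $t(K)=t$ and $\sum t_i=2t-1$.
\item For every $t\ge n-1$ there are nontrivial knots $K_i\subset M_i$, where $M_1$ is a connected sum of copies of $\mathbb RP^3$ and $M_i=S^3$ for $i\ge2$, with $t(K)=t$ and $\sum t_i=2t$.
\item Given positive integers with $t_1\ge t_2+\dots+t_n$, the least value of $t(K)$ over all knots in $S^3$ with these tunnel numbers is $\max\{t_1,\ t_2+\dots+t_n+1\}$.
\end{enumerate}
\end{thm}

So for each $n\ge 2$ the \emph{degeneration ratio} $1-t(K)/\sum t_i$ of \cite{SS2} has supremum $\frac12$ over nontrivial knots in $S^3$, and the supremum is not attained. For two summands we obtain a complete answer.

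\begin{thm}[The Range Theorem]\label{thm:range}
Let $t_1\ge t_2\ge1$ and $t$ be integers. There are knots $K_1,K_2\subset S^3$ with $t(K_i)=t_i$ and $t(K_1\#K_2)=t$ if and only if
$$\max\{t_1,\ t_2+1\}\ \le\ t\ \le\ t_1+t_2+1 .$$
If $t_1\ge3$, the least value is attained by prime knots.
\end{thm}

The main source of examples is the following.

\begin{thm}[The Absorption Theorem]\label{thm:abs}
There are prime knots $L_t\subset S^3$ $(t\ge3)$ and $J_m\subset S^3$ $(m\ge1)$, with $t(L_t)=t$ and $t(J_m)=m$, such that for any $r\ge0$ and any 2-bridge knots $B_1,\dots,B_r$,
$$t(L_t\#J_m\#B_1\#\cdots\#B_r)\ \le\ \max\{t,\ m+r+1\}.$$
The knot $J_1$ is a trefoil.
\end{thm}

\begin{rmks}
(1) Two cases are left open. For $n\ge3$ we do not find the least value of $t(K)$ for a prescribed tuple $(t_1,\dots,t_n)$ in which every entry is less than the sum of the others. We also do not treat $S^1\times S^2$ summands.

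(2) The idea of cutting an untelescoped Heegaard splitting along the decomposing annuli, and paying one tunnel for each dipping annulus, is due to Scharlemann and Schultens \cite{SS2}. Our numbers $e$ and $b$ are Morse-theoretic versions of the net extent and the net number of bridges of Taylor and Tomova, and Proposition \ref{pro:cut} is a form of their additivity theorem \cite{TT}. The new step in the lower bound is Proposition \ref{pro:key}, which shows that many of these tunnels are unnecessary. Its planar case is close to the amalgamation of bridge spheres by He and Taylor \cite{HT}.

(3) The knots $L_t$ extend the free tangle examples of \cite{Mo1,No}, and are stacked from levels in the spirit of Eudave-Mu\~noz \cite{EM}. We compute their tunnel numbers by counting homomorphisms to a symmetric group.
\end{rmks}

\section{Background}\label{sec:back}

All manifolds are compact and orientable. The exterior $X=X_1\star\dots\star X_n$ of a connected sum is obtained by gluing the $X_i$ along $n-1$ meridional \emph{decomposing annuli}. We use the following published results.

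\begin{enumerate}
\item[(A)] \cite{SS1} A sum of $n$ nontrivial knots in $S^3$ has tunnel number at least $n$.
\item[(B)] \cite{Sch} For knots in $S^3$, $t(K_1\#K_2)\ge\max\{t_1,t_2\}$.
\item[(C)] \cite{KRadd} For all $t_1,t_2\ge1$ there are knots in $S^3$ with these tunnel numbers and $t(K_1\#K_2)=t_1+t_2+1$.
\item[(D)] \cite{Mo1} There is a knot in $S^3$ of tunnel number two whose sum with any 2-bridge knot has tunnel number two. By (A) it is prime.
\item[(E)] \cite{ST}, \cite[Section 2]{SS2} An irreducible knot exterior $X$ has a generalized Heegaard splitting $X=V_1\cup W_1\cup\dots\cup V_s\cup W_s$ with the following properties. The $V_j$ and $W_j$ are unions of compression bodies, $\del X=\del_-V_1$, $\del_+V_j=\del_+W_j$, $\del_-W_j=\del_-V_{j+1}$, and
$$\sum_j\big(\chi(\del_-W_j)-\chi(\del_+W_j)\big)=2t(K).$$
Any incompressible surface can be isotoped to meet the surfaces $\del_\pm W_j$ only in essential curves.
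\item[(F)] \cite{Ca} For odd $l$, a given $l$-cycle on $l$ letters is a product of two $l$-cycles in exactly $2(l-1)!/(l+1)$ ways.
\end{enumerate}

It is convenient to count handles. Let $R$ be a 3-manifold and $A\subset\del R$ a subsurface, possibly empty. Consider the handle decompositions that build $R$ from a collar of $A$. The \emph{cost} of such a decomposition is the number of 1-handles minus the number of 0-handles, and $h(R,A)$ is the least cost. It depends only on the isotopy class of $A$, so we shrink subsurfaces without comment.

If $Y$ is the exterior of a knot $J$, then $h(Y,\emptyset)=t(J)$. Indeed, after reordering, the 0- and 1-handles of a decomposition of cost $r$ form a genus $r+1$ handlebody whose complement is a compression body.

Costs add under gluing. If $R=R'\cup_FR''$, and $A'\subset\del R'$ and $A''\subset\del R''$ miss $F$, then
$$h(R,A'\cup A'')\le h(R',A')+h(R'',F\cup A'').$$

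A \emph{round handle} is a copy of $S^1\times[0,1]^2$ attached along the two annuli $S^1\times\{0,1\}\times[0,1]$. It consists of a 1-handle and a 2-handle, so it costs $1$. A solid torus costs $0$. Hence, for an annulus $B\subset\del R$ disjoint from $A$,
\begin{equation}\label{eq:ann}
h(R,A)\ \le\ h(R,A\cup B)\ \le\ h(R,A)+1 .
\end{equation}
For the left inequality, build the collar of $B$ as a solid torus. For the right one, join the collar of $B$ to the rest of $R$ by a round handle.

\section{Basic constructions}\label{sec:basic}

Let $Y$ be a knot exterior, with $\del Y$ fibered by meridians.

\begin{dfn}
A \emph{height function} on $Y$ is a Morse function $f\colon Y\to\mathbb R$ without critical points on $\del Y$ that is constant on each meridian and induces a Morse function on the circle of meridians. The \emph{events} of $f$ are its critical points and the critical meridians of $f|_{\del Y}$. We assume that they have distinct heights.

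A minimum of $f|_{\del Y}$ is a \emph{birth} if it is a local minimum of $f$ on $Y$, and a \emph{cut} otherwise. A maximum of $f|_{\del Y}$ is a \emph{death} if it is a local maximum of $f$ on $Y$, and a \emph{tube} otherwise. With $c_j$ the number of critical points of index $j$, put
$$e(f)=c_2-c_3,\qquad b(f)=\#\text{deaths}-\#\text{cuts}.$$
\end{dfn}

As the height increases, the level surface gains an annular component at a birth and loses one at a death. At a cut it is cut open along a simple closed curve. At a tube two of its boundary circles are joined by an annulus.

We always build $Y$ from the top down. A point of index $j$ then contributes a $(3-j)$-handle. A death contributes a solid torus, which is a collar of a meridional annulus. A cut contributes a round handle, one of whose two free sides lies in $\del Y$. Births and tubes do not change the homeomorphism type. So if $D\subset\del Y$ is an annular neighborhood of the deaths,
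\begin{equation}\label{eq:top}
h(Y,\emptyset)\ \le\ h(Y,D)\ \le\ e(f)+\#\text{cuts}.
\end{equation}

A Morse position of the knot gives a height function without cuts or tubes. Each maximum of the knot gives a point of index $2$ and a death, and each minimum gives a birth and a point of index $1$. For a 2-bridge position, or a $(1,1)$-position of a torus knot, we get $e=1$. Gluing along an annulus at a death, we see from \eqref{eq:top} that
\begin{equation}\label{eq:plus}
t(J\#J')\le t(J)+1\qquad\text{if $J'$ is a 2-bridge knot or a torus knot.}
\end{equation}
By (A), a sum of $r$ such knots has tunnel number exactly $r$.

\begin{lem}\label{lem:abs}
Suppose that the exterior $Y$ of $J$ has a height function $f$ with $q$ cuts. For any 2-bridge knots $B_1,\dots,B_r$,
$$t(J\#B_1\#\cdots\#B_r)\le e(f)+\max\{q,r\}.$$
If $J$ is a nontrivial knot in $S^3$, then $e(f)\ge1$.
\end{lem}

\begin{proof}
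Let $O$ be the round handle of a cut. It is a collar of a meridional annulus in $\del Y$. Replace $O$ by the exterior of $B_1$, matching the $S^1$ factor of $\del O$ with the meridian and the two attaching annuli with the annuli at the two deaths of $B_1$. This turns $Y$ into the exterior of $J\#B_1$. By \eqref{eq:top} the new piece costs at most $1$, as $O$ did. Do this for as many $B_i$ as there are cuts, and use \eqref{eq:plus} for the rest. For the last statement take $r=q$. Then (A) gives $q+1\le e(f)+q$.
\end{proof}

Next we produce height functions from a Heegaard splitting.

\begin{lem}\label{lem:cb}
Let $C$ be a compression body and $\A\subset C$ a union of disjoint incompressible annuli, each meeting $\del_+C$. There is a Morse function on $C$ such that:
\begin{enumerate}
\item it is constant and minimal on $\del_+C$, and constant and maximal on $\del_-C$;
\item its critical points have index $2$ or $3$ and miss $\A$;
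\item its level curves on $\A$ are core curves, with no critical curve on an annulus that meets $\del_-C$, and a single nondegenerate maximum on every other annulus.
\end{enumerate}
\end{lem}

\begin{proof}
We induct on the genus of $\del_+C$ and then on the number of annuli. A ball contains no incompressible annulus. If $C$ is a product and all the annuli meet $\del_-C$, they can be taken to be vertical. Otherwise we claim that one of two reductions applies.
\begin{enumerate}
\item[(i)] Some essential disk misses $\A$. Compress along it, using one point of index $2$.
\item[(ii)] Some annulus is parallel into $\del_+C$ through a solid torus whose interior misses $\A$. Sweep the level surface across this solid torus, creating one maximum on that annulus.
\end{enumerate}
In both cases induction applies to what is left of $C$.

If $C$ is a product, the annuli that miss $\del_-C$ are boundary parallel, and an innermost one gives (ii). If $C$ is not a product, choose an essential disk meeting $\A$ minimally. The intersection consists of arcs that are essential in $\A$. If it is empty we have (i). If not, an outermost arc cuts off a $\del$-compressing disk $\Delta$ for some annulus $A$, with interior disjoint from $\A$. The frontier of a neighborhood of $A\cup\Delta$ has a disk component that misses $\A$. If this disk is essential we have (i). Otherwise it cuts off a ball, which contains none of the annuli, and we have (ii) for $A$.
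\end{proof}

\begin{pro}\label{pro:cut}
Suppose that every sphere in every $M_i$ separates, that every $X_i$ is irreducible, and that no $K_i$ is the unknot in $S^3$. For $n\ge2$ there are height functions $f_i$ on $X_i$ with
$$\sum_i e(f_i)=t(K),\qquad \sum_i b(f_i)=n-1 .$$
\end{pro}

\begin{proof}
The decomposing annuli are essential and $X$ is irreducible. Put the annuli in the position given by (E), with as few curves of intersection as possible. They are cut into incompressible subannuli. None of these has both boundary circles on the negative boundary of its compression body. Such a subannulus would be boundary parallel, contradicting either minimality or the essentiality of the decomposing annuli.

Apply Lemma \ref{lem:cb} to each $W_j$, and upside down to each $V_j$, and stack the results. This gives a Morse function $f$ on $X$, minimal on $\del X$, with $c_2-c_3=t(K)$. On each decomposing annulus $f$ has one more circle of maxima than interior circles of minima.

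Cut $X$ along the annuli. Round off each annulus of $X_i\cap\del X$, together with its corners, to a single birth, and perturb the heights. This defines $f_i$. A maximum on a decomposing annulus is a death on one side and a tube on the other, because the normal derivative of $f$ is nonzero there. Likewise a minimum is a birth on one side and a cut on the other. So each decomposing annulus contributes $1$ to $\sum b(f_i)$.
\end{proof}

\section{Numerical bounds}\label{sec:num}

Throughout this section $Y$ is the exterior of a knot $J$ in a closed manifold in which every sphere separates, and $f$ is a height function on $Y$. We call $f$ \emph{planar} if all components of its regular levels have genus zero.

\begin{pro}\label{pro:key}
If $f$ is planar, then $b(f)=e(f)+1$ and $t(J)\le e(f)$. If $f$ is not planar, then $t(J)\le 2e(f)-b(f)$.
\end{pro}

We first set up some language. The Reeb graph $\Gamma$ of $f$ has a vertex for each event and an edge for each family of regular level components. Choose one surface from each family, and identify it with the edge. These surfaces cut $Y$ into pieces $Q_v$, one for each vertex $v$.

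A point of index $2$ or a cut has one lower edge. It has either one upper edge, whose genus is smaller by one, or two upper edges, whose genera add up to that of the lower edge. Points of index $1$ and tubes behave in the same way upside down. All other events are leaves of $\Gamma$, and their edges are spheres or annuli.

A planar edge $F$ caps off to a sphere, so it separates $Y$. The part of $Y$ adjacent to $F$ from above is the \emph{upper branch} at $F$, and the other part is the \emph{lower branch}. Note that an upper branch may contain points lower than $F$. The \emph{strings} of a branch $R$ are the annular components of $R\cap\del Y$, and $\St_R$ is their union. Cutting along all planar edges divides $\Gamma$ into \emph{blocks}. A cut is \emph{closing} if its only upper edge is an annulus.

Give a point of index $2$ weight $2$, a point of index $3$ weight $-2$, a cut weight $1$, a death weight $-1$, and every other event weight $0$. Let $\omega(R)$ be the total weight of the events in $R$. Thus $\omega(Y)=2e(f)-b(f)$.

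\begin{lem}\label{lem:branch}
Let $R$ be a branch at a planar edge $F$. Assume that $R$ does not contain $\del Y$, or that $f$ has no closing cut. If $R$ is a lower branch, then $h(R,F)\le\omega(R)$. If $R$ is an upper branch, then it is of at least one of the following types:
$$\text{\rm(a)}\ \ h(R,\emptyset)\le\omega(R),\qquad\qquad \text{\rm(b)}\ \ h(R,\St_R)\le\omega(R)+1 .$$
\end{lem}

\begin{proof}
By \eqref{eq:ann}, an upper branch $U$ of either type satisfies
\begin{equation}\label{eq:star}
h(U,s)\le\omega(U)+1\qquad\text{if $s$ is empty or is one string of $U$.}
\end{equation}
We induct on the number of events in $R$. Let $\mathcal B$ be the block of $R$ adjacent to $F$. The other planar edges at $\mathcal B$ bound smaller branches in $R$, and the lemma holds for these.

\begin{description}
\item[Case One: $R$ is a lower branch, or $\mathcal B$ contains a nonplanar edge]
In this case $\mathcal B$ contains no death and no point of index $3$. By the relations between genera, a vertex $v$ of $\mathcal B$ has at most one planar upper edge other than $F$, and it has one only if it is a cut or has index $2$. When there is such an edge, let $U$ be its upper branch.

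Start from a collar of $F$ if $R$ is a lower branch, and from the empty set otherwise. Add the pieces $Q_v$, $v\in\mathcal B$, in order of decreasing height, each together with its branch $U$. If $v$ has no such branch, the step costs at most $\omega(v)$. We check that otherwise it costs at most $\omega(v)+\omega(U)$.
\begin{itemize}
\item If $v$ has index $2$, build $U$ by \eqref{eq:star} and add the 1-handle. The cost is at most $\omega(U)+2$.
\item If $v$ is a cut with two upper edges, regard its round handle as a collar of an annulus on the part already built. Attach $U$ to it along one string. By \eqref{eq:star} the cost is at most $\omega(U)+1$.
\item If $v$ is a cut with one upper edge and $U$ has type (a), build $U$ and add the round handle. The cost is at most $\omega(U)+1$.
\item Suppose that $v$ is a cut with one upper edge and $U$ has type (b). The round handle joins two different strings of $U$. Otherwise $v$ would be closing and $R$ would contain $\del Y$. Build the round handle first, as a solid torus of cost $0$, and attach $U$ to it along these two strings. By \eqref{eq:ann} the cost is at most $\omega(U)+1$.
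\end{itemize}
Finally attach each lower branch $L$ hanging from $\mathcal B$, at cost at most $\omega(L)$. The total is at most $\omega(R)$. So $h(R,F)\le\omega(R)$ if $R$ is a lower branch, and $R$ has type (a) if it is an upper branch.

\item[Case Two: $R$ is an upper branch and $\mathcal B$ is one vertex $v$]
All edges at $v$ are planar, so $v$ has valence $1$ or $3$, and $F$ is a lower edge of $v$.
\begin{itemize}
\item If $v$ has index $3$, then $R$ is a ball of cost $-1$. If $v$ is a death, then $R$ is a collar of its string. In both cases $R$ has type (b).
\item Suppose that $v$ is a tube or has index $1$. Then $R$ consists of $Q_v$, an upper branch $U$, and a lower branch $L$. Build $U$, add $Q_v$ at no cost, and attach $L$ at cost at most $\omega(L)$. If $U$ has type (a), so does $R$. Suppose that $U$ has type (b). Each string of $R$ has two ends on $F$, and at most one circle of $\del F$ leads to the tube rather than into $U$. So each string of $R$ contains a string of $U$, and by \eqref{eq:ann}
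$$h(R,\St_R)\le h(R,\St_U)\le\omega(U)+1+\omega(L)=\omega(R)+1 .$$
\item Suppose that $v$ has index $2$, with upper branches $U_1,U_2$. Then $R$ is $U_1\sqcup U_2$ together with a 1-handle, and $\omega(R)=\omega(U_1)+\omega(U_2)+2$. If both branches have type (b), so does $R$. If one has type (a), then so does $R$, by \eqref{eq:star} applied to the other.
\item Suppose that $v$ is a cut, with upper branches $U_1,U_2$. Then $\omega(R)=\omega(U_1)+\omega(U_2)+1$. If $U_1$, say, has type (a), build it and attach $U_2$ along one string. By \eqref{eq:star}, $R$ has type (a). If both have type (b), regard the round handle as the collar of the string of $R$ through $v$. Building $U_1$ and $U_2$ on all their strings gives $h(R,\St_R)\le\omega(U_1)+\omega(U_2)+2$, so $R$ has type (b).\qedhere
\end{itemize}
\end{description}
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
Suppose that $f$ is planar. Then $\Gamma$ is a tree, and every cut and every point of index $2$ has two upper edges. Counting each edge at its lower end gives
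$$1=\chi(\Gamma)=c_3+\#\text{deaths}-c_2-\#\text{cuts}=b(f)-e(f).$$
There is no closing cut. Split $Y$ at any edge and apply Lemma \ref{lem:branch} to the two branches. This gives $t(J)\le\omega(Y)+1=e(f)$.

Suppose that $f$ is not planar and has no closing cut. Apply the procedure of Case One to a block with a nonplanar edge, starting from the empty set. This gives $t(J)\le\omega(Y)$.

Suppose finally that $v$ is a closing cut. Let $F$ be the annulus above it, with upper branch $U$ and lower branch $L$. The lower edge of $v$ is a torus. It bounds a submanifold $L'\subset L$ that misses $\del Y$, and $L\cong L'$. Let $e'$ be $c_2-c_3$, counted in $L'$. Since $\chi(L')=0$, this also equals $c_1-c_0$, so building $L'$ from the bottom gives $0\le h(L',\emptyset)\le e'$. Therefore $h(L,\emptyset)\le 2e'=\omega(L)-1$. The branch $U$ does not contain $\del Y$, and $F$ is isotopic in $\del U$ to the string of $U$. By \eqref{eq:star},
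$$t(J)\le h(L,\emptyset)+h(U,F)\le\omega(L)+\omega(U)=\omega(Y).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num}]
Every sphere in $M_i$ separates. Heegaard genus is additive under connected sum of manifolds (Haken), so splitting a closed summand off $X_i$ lowers $t_i$ and $t(K)$ by the same amount. We may therefore assume that each $X_i$ is irreducible. We may also discard unknots in $S^3$, and assume that $n\ge2$.

Take the functions $f_i$ of Proposition \ref{pro:cut}, and let $I$ be the set of those $i$ for which $f_i$ is not planar. If $I$ were empty we would have $n-1=\sum(e(f_i)+1)=t(K)+n$. So $I\ne\emptyset$. By Proposition \ref{pro:key}, $t_i\le2e(f_i)-b(f_i)$ for $i\in I$, and $t_i\le e(f_i)=2e(f_i)-b(f_i)+1$ for $i\notin I$. Adding,
$$\sum t_i\ \le\ 2t(K)-(n-1)+(n-|I|)\ =\ 2t(K)+1-|I| .$$
This proves the first inequality, and also the second if $|I|\ge2$.

Suppose that the knots are nontrivial knots in $S^3$ and that $I=\{1\}$. By Lemma \ref{lem:abs}, $e(f_1)\ge1$, so $t(K)=\sum e(f_i)\ge1+\sum_{i\ge2}t_i$. By (B), $t(K)\ge t_1$. The sum of these two inequalities is the one required.
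\end{proof}

\section{Proof of the Absorption Theorem}\label{sec:abs}

Fix $t\ge3$ and put $k=t-2$. Choose a prime $N$ with $N!>N^{9k+15}$, and put $\lambda=(N-1)!$. By Wilson's theorem $N$ divides $\lambda+1$. So in the symmetric group $\Sym$ every $N$-cycle satisfies $\sigma^{\lambda+1}=1$, and every other element satisfies $\sigma^\lambda=1$.

\subsection*{A twist that certain homomorphisms do not detect}
Let $T$ be the torus $\widehat T=\mathbb R^2/\mathbb Z^2$ with small open disks removed around $(\frac14,\frac14)$ and $(\frac34,\frac34)$. Call its boundary circles $x$ and $y$ respectively. Let $\alpha,\delta$ be the horizontal circles with second coordinate $0,\frac12$. Let $c,c'$ be the vertical circles with first coordinate $0,\frac12$. Writing $D$ for a Dehn twist, put
$$\varphi=D_c^{\lambda+1}D_{c'}^{-\lambda}.$$
On $\widehat T$ the map $\varphi$ is isotopic to $D_c$. So there $\varphi(\alpha)$ has class $\alpha\pm c$, and meets $\alpha$ once up to isotopy.

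Let $P$ be the four-holed sphere obtained from $T$ by removing an open neighborhood of $\alpha$. Name its two new boundary circles $\alpha^\pm$, so that $\delta$ separates $x,\alpha^+$ from $y,\alpha^-$. Let $\rho_0\colon\pi_1(P)\to\Sym$ be the homomorphism with abelian image that sends $x,\alpha^+$ to $(1\,2)$ and $y,\alpha^-$ to $(3\,4)$. We identify $\varphi(P)$ with $P$ by $\varphi$.

Base $\pi_1(T)$ at $\alpha\cap c$. Call $\rho\colon\pi_1(T)\to\Sym$ \emph{good} if $\rho(\delta)=1$, $\rho(c)$ is an $N$-cycle, and $\rho(\alpha)$ and $\rho(c\alpha c^{-1})$ are disjoint transpositions.

\begin{lem}\label{lem:good}
The restrictions of a good homomorphism $\rho$ to $P$ and to $\varphi(P)$ are both conjugate to $\rho_0$.
\end{lem}

\begin{proof}
The curve $\delta$ cuts $P$ into two pairs of pants. Since $\rho(\delta)=1$, the other two boundary circles of each pair of pants have the same image. Connect $\alpha^+$ and $\alpha^-$ to a base point along the arc $c\cap P$. Their images are then conjugate, as a pair, to the two given disjoint transpositions. This proves the statement for $P$.

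The curves $c$, $c'$ and $x$ bound a pair of pants. So $\rho(c')$ is conjugate to the product of an $N$-cycle and a transposition, and hence is not an $N$-cycle. Thus $\rho(c)^{\lambda+1}=\rho(c')^{\lambda}=1$. The map $\varphi$ changes a loop only by inserting conjugates of $c^{\pm(\lambda+1)}$ and $(c')^{\pm\lambda}$. Therefore $\rho\circ\varphi_*$ is conjugate to $\rho$.
\end{proof}

We build the exterior of $L_t$ from pieces with marked copies of $P$ in their boundaries. A homomorphism from the fundamental group of a piece to $\Sym$ is \emph{admissible} if its restriction to each marked copy is conjugate to $\rho_0$.

\subsection*{The middle piece}
Let $Z=T\times[0,1]$, with marked surfaces $P\times\{0\}$ and $\varphi(P)\times\{1\}$. The rest of $\del Z$ consists of four annuli. Attaching 2-handles along them gives $\widehat T\times[0,1]$ with 2-handles on opposite sides along curves that meet once. This is $S^2\times[0,1]$.

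The group $\pi_1(T)$ is free on $\alpha$, $c$ and $\delta$. There are $(N-3)!$ different $N$-cycles taking $1$ to $3$ and $2$ to $4$. So by Lemma \ref{lem:good}, $Z$ has at least $(N-3)!\ge N!/N^3$ admissible homomorphisms.

\subsection*{The end piece}
The exterior of the $(N,N-2)$ torus knot is a union of solid tori $H_1,H_2$ along an annulus, whose core winds $N$ times around $H_1$ and $N-2$ times around $H_2$. Drill out a spanning arc of this annulus. The result $E$ is a genus two handlebody, the union of $H_1$ and $H_2$ along a disk. So $\pi_1(E)$ is free on generators $z_1,z_2$ of the groups $\pi_1(H_1)$, $\pi_1(H_2)$.

Identify $\widehat T$ with the boundary of the torus knot exterior so that the annulus is bounded by the horizontal circles at heights $\frac14$ and $\frac34$, the drilled arc joins $x$ to $y$, $\delta\subset\del H_1$, and $\alpha\subset\del H_2$. Then $T\subset\del E$. The loop $\delta$ is conjugate to $z_1^N$, and after a simultaneous conjugation
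$$\alpha=z_2^{N-2},\qquad c=z_1^pz_2^q .$$
The arc $c\cap H_1$ closes up through the gluing disk to a simple curve on $\del H_1$ that meets $\delta$ once. Hence $\gcd(p,N)=1$, and similarly $\gcd(q,N-2)=1$.

We adjust the identification twice. Twisting along $\alpha$ changes $q$ by the odd number $N-2$, so we may assume that $q$ is even. Twisting along $\delta$ leaves $q$ unchanged, and changes the class of $c$ in $\widehat T$ by multiples of $\alpha$. The meridian of the torus knot meets $\alpha$ once, so we may also assume that $\varphi(\alpha)$ is this meridian in $\widehat T$.

The marked surface of $E$ is $\varphi(P)$. The rest of $\del E$ consists of two annuli, namely the frontier of the drilled arc and a neighborhood of $\varphi(\alpha)$. Attaching 2-handles along them gives the torus knot exterior with a 2-handle along a meridian. This is a ball.

\begin{lem}
The piece $E$ has at least $(N!)^2/N^7$ admissible homomorphisms.
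\end{lem}

\begin{proof}
Choose a cyclic permutation $\eta$ of $\{3,\dots,N\}$ of length $N-2$. There are $(N-3)!$ choices. Next choose another one, $\bar\xi$, such that $\bar\xi\eta$ is also an $(N-2)$-cycle. By (F) there are $2(N-3)!/(N-1)$ choices. Insert $1$ and $2$ into two different gaps of the cycle $\bar\xi$, obtaining an $N$-cycle $\xi$. Then $\xi\eta$ arises from $\bar\xi\eta$ by inserting $1$ and $2$ into two different gaps. So it is an $N$-cycle that moves $\{1,2\}$ off itself.

Choose $p',q'$ with $pp'\equiv1\pmod N$ and $qq'\equiv1\pmod{N-2}$, and put
$$\rho(z_1)=\xi^{p'},\qquad\rho(z_2)=\eta^{q'}\cdot(1\,2).$$
Then $\rho(\delta)=1$ and $\rho(\alpha)=(1\,2)$. Since $q$ is even, $\rho(c)=\xi\eta$. So $\rho$ is good on $T$, and is admissible by Lemma \ref{lem:good}. Different choices of $(\eta,\bar\xi)$ give different homomorphisms.
\end{proof}

\subsection*{The knot $L_t$}
Let $\psi\colon P\to P$ be a homeomorphism that exchanges $x$ with $\alpha^+$ and preserves $y$ and $\alpha^-$. It preserves $\rho_0$. Stack a copy of $E$, then $k-1$ copies of $Z$, then an inverted copy of $E$, making each of the $k$ gluings by $\psi$. Call the result $Y$. It is the exterior of a link in a union of two balls and $k-1$ copies of $S^2\times[0,1]$, that is, in $S^3$.

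The pieces carry evident height functions. In the lower copy of $E$ there are one point of index $0$ and two of index $1$. They are followed by a cut $u_0$ that creates $x$ and $y$, and a cut $u_1$ along $\varphi(\alpha)$. In the $j$th copy of $Z$ there is a tube $v_j$ joining $\alpha^+$ to $\alpha^-$, followed by a cut $u_{j+1}$ along $\varphi(\alpha)$. In the upper copy of $E$ there are tubes $v_k$ and $v_{k+1}$, followed by two points of index $2$ and one of index $3$. So $e=1$, and the critical meridians are ordered by height as
$$u_0<u_1<v_1<u_2<v_2<\dots<u_k<v_k<v_{k+1}.$$

Follow the circle $x$ upward from $u_0$. At the $j$th gluing it becomes $\alpha^+$. It rises to $v_j$, descends along $\alpha^-$ to $u_j$, and rises along $\alpha^+$ to become $x$ again. The circle $y$ runs monotonically from $v_{k+1}$ down to $u_0$. So $\del Y$ is a single torus, on which the critical meridians have the cyclic order
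$$u_0,\ v_1,\ u_1,\ v_2,\ u_2,\ \dots,\ v_k,\ u_k,\ v_{k+1}.$$
Let $L_t$ be the knot with exterior $Y$.

\begin{pro}\label{pro:L}
At least $(N!)^{k+3}/N^{7k+11}$ homomorphisms $\pi_1(Y)\to\Sym$ send a meridian to a transposition. The knot $L_t$ is prime and has tunnel number $t$.
\end{pro}

\begin{proof}
The homomorphism $\rho_0$ has at most $N^4$ conjugates, and the admissible homomorphisms of a piece are permuted by conjugation. So at least a fraction $N^{-4}$ of them restrict to any prescribed conjugate of $\rho_0$ on a given marked surface. Extending over one piece at a time by van Kampen's theorem, we obtain at least
$$\Big(\frac{(N!)^2}{N^7}\Big)^2\Big(\frac{N!}{N^3}\Big)^{k-1}N^{-4k}=\frac{(N!)^{k+3}}{N^{7k+11}}$$
homomorphisms. They all send the meridian $x$ to a transposition.

This number exceeds $(N!)^{k+2}$, so $\pi_1(Y)$ cannot be generated by $k+2$ elements. Hence $g(Y)\ge k+3$ and $t(L_t)\ge k+2$. On the other hand $e=1$ and there are $k+1$ cuts. By Lemma \ref{lem:abs}, both $L_t$ and its sum with $k+1$ trefoils have tunnel number at most $k+2$. By (A), $L_t$ is prime.
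\end{proof}

\subsection*{The knot $J_m$}
Let $J_1$ be a trefoil. For $m\ge2$ let $J_m$ be the pretzel knot with $m+1$ columns $(3,\dots,3,3)$ if $m$ is even, and $(3,\dots,3,6)$ if $m$ is odd. Like every Montesinos knot with at least three nontrivial tangles, it is prime. The first homology of its double branched cover has rank $m$ over $\mathbb Z/3$. So its group surjects onto the generalized dihedral group $(\mathbb Z/3)^m\rtimes\mathbb Z/2$, which needs $m+1$ generators. Thus $t(J_m)\ge m$.

Take as height the direction along the row of columns. The first column, together with the two long closing arcs, is a rational tangle, so it can be drawn with two minima and no maxima. In the same way the last column can be drawn with two maxima and no minima. In each of the $m-1$ other columns, either of the two strings can be made monotone. The other string then spirals around it with one maximum and one lower minimum. Put all these spirals on the same strand.

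The resulting height function on the exterior $Y'$ of $J_m$ has $e=m$, and has no cuts or tubes. In particular $t(J_m)=m$. Its births $a_j,a'$ and deaths $d_j,d'$ have the cyclic order
$$a_0,\ d_1,\ a_1,\ \dots,\ d_{m-1},\ a_{m-1},\ d_m,\ a',\ d',$$
and their heights satisfy
$$a_0<a_1<d_1<a_2<\dots<a_{m-1}<d_{m-1}<\min\{d_m,d'\}.$$
For $m=1$ we use a 2-bridge position, which has the same form.

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Only the inequality remains to be proved. Put $l=\min\{m,k+1\}$ and $v_0=u_0$. Reparametrize the height on $Y'$ so that $a_j$ is level with $u_j$ for $0\le j<l$, $d_j$ is level with $v_j$ for $1\le j<l$, and both $d_l$ and $d'$ lie at heights between $v_{l-1}$ and $v_l$.

Let $A'\subset\del Y'$ be the annulus that starts at $d'$, passes through $a_0,d_1,\dots,a_{l-1}$, and ends at $d_l$. Let $A\subset\del Y$ be the annulus that starts at the height of $d'$ on the descent from $v_{k+1}$ to $u_0$, passes through $u_0,v_1,\dots,u_{l-1}$, and ends at the height of $d_l$ on the ascent to $v_l$. Glue $A$ to $A'$, preserving heights. The result is the exterior of $L_t\#J_m$, for a suitable orientation of $J_m$.

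In the interior of $A$, cuts are matched with births and tubes with deaths. So the normal derivatives have compatible signs, and the two functions join without new critical points. Near each end of $A$ the picture is $S^1$ times a region of the $(s,z)$-plane, where $z$ is the height. We may take $Y=\{s\le0\}$ and $Y'=\{0\le s\le-z\}$, with the death at the corner. The union is $\{s\le\max(0,-z)\}$, and the height is monotone along its smoothed boundary.

We have therefore built a height function with $e=m+1$, whose only cuts are $u_l,\dots,u_k$. By Lemma \ref{lem:abs} the tunnel number in the theorem is at most
$$m+1+\max\{k+1-l,\ r\}=\max\{t,\ m+r+1\}.\qedhere$$
\end{proof}

\section{Sharpness, and the range for $n=2$}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) If $t=2$ then $n=2$, and we use (D). If $t\ge3$, take $L_t$, $J_{t-n+1}$, and $n-2$ trefoils. Their tunnel numbers add up to $2t-1$. Theorem \ref{thm:abs} gives $t(K)\le t$, and (B) gives $t(K)\ge t$.

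(2) Let $K_1$ be the sum of $t+1$ copies of a core of a genus one splitting of $\mathbb RP^3$. Its exterior consists of $t+1$ solid tori joined by $t$ round handles, each a collar of a meridional annulus in the boundary. So $t_1\le t$. Let $K_2,\dots,K_n$ be nontrivial sums of trefoils, using $t$ trefoils in all. Replacing the round handles by trefoil exteriors, as in Lemma \ref{lem:abs}, gives $t(K)\le t$. The ambient manifold has Heegaard genus $t+1$, so $t_1=t(K)=t$. Also $\sum_{i\ge2}t_i=t$.

(3) The lower bound follows from (B) and Theorem \ref{thm:num}. For $i\ge2$ let $K_i$ be a sum of $t_i$ trefoils. If $t_1\ge3$, take $K_1=L_{t_1}$ and apply Theorem \ref{thm:abs} with $m=1$. If $t_1=2$, take the knot of (D), and use \eqref{eq:plus} if there is a second trefoil. If $t_1=1$, take a trefoil.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
By Theorem \ref{thm:sharp}(3) the least value is $\max\{t_1,t_2+1\}$. When $t_1\ge3$ it is attained by the prime knots $L_{t_1}$ and $J_{t_2}$, by Theorem \ref{thm:abs}. The greatest value is $t_1+t_2+1$, by (C). The value $t_1+t_2$ is attained by sums of trefoils. If $t_1\le2$ there are no other integers in the interval.

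Now let $t_1=k+2\ge3$. It suffices to realize $t_1+d$ for each $d$ with $1\le d\le t_2$. Take $K_1=L_{t_1}$, with $N$ as in Section \ref{sec:abs}. Let $K_2$ be the sum of $t_2-d$ trefoils and $d$ copies of the $(N,N-1)$ torus knot, so that $t(K_2)=t_2$. Since $t_2-d\le k+1$, Lemma \ref{lem:abs} and \eqref{eq:plus} give $t(K_1\#K_2)\le t_1+d$.

The torus knot has group $\langle z,w\mid z^N=w^{N-1}\rangle$, with meridian $z^{-1}w$. Given a transposition $\tau=(i\,j)$, send $z$ to any of the $(N-2)!$ different $N$-cycles $\sigma$ with $\sigma(i)=j$. Send $w$ to $\sigma\tau$, which is an $(N-1)$-cycle. This gives $(N-2)!$ homomorphisms taking the meridian to $\tau$. Each trefoil group has at least one such homomorphism, the one with cyclic image.

The group of a connected sum is the amalgam of the groups of the summands along a meridian. By Proposition \ref{pro:L}, the group of $K_1\#K_2$ therefore has at least
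$$\frac{(N!)^{k+3+d}}{N^{7k+11+2d}}\ >\ (N!)^{k+2+d}$$
homomorphisms to $\Sym$. Here we used $d\le k+2$ and the choice of $N$. So the group needs at least $k+3+d$ generators, and $t(K_1\#K_2)\ge t_1+d$.
\end{proof}

\end{document}
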